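\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}{Problem}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\MT}{\mathit{MT}}

\title{Towers of surface bundles and symplectic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $a$ be a rational cohomology class of degree two on a connected space. We show that every homology class of degree $2n$ on which $a^n$ is positive has a multiple represented by an iterated surface bundle with a symplectic form in the class $a$. It follows that, below the middle dimension of a rational symplectic manifold, every class of positive volume has a multiple represented by a symplectic submanifold. In particular, Diaz's bound $g-2$ for the dimension of a complete family of curves of genus $g$ is attained, for every $g$, by a closed family on which the Weil--Petersson form is symplectic. Kodaira's construction reaches only dimensions of order $\log g$.
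\end{abstract}

\section{Introduction}

A \emph{tower of height $n$} is a sequence of smooth oriented fiber bundles
\[
E=E_n\to E_{n-1}\to\dots\to E_0=\text{point}
\]
whose fibers are closed connected surfaces of genus at least two. Atiyah \cite{Atiyah} and Kodaira \cite{Kodaira} found holomorphic towers of height two with non-zero signature, and hence complete curves in the moduli space $\M_g$. Bryan and Donagi \cite{BD} reduced the genus of the base to two, the least possible value. Repeating the construction gives taller towers and larger complete subvarieties of $\M_g$. The corresponding question of economy is then the following.

\begin{problem}[see \cite{HM}]\label{prob}
What is the smallest $g$ for which $\M_g$ contains a complete subvariety of dimension $d$?
\end{problem}

Diaz \cite{Diaz} proved that $g\ge d+2$. Each branched cover in Kodaira's construction at least doubles the genus, and the known examples all have $g$ exponential in $d$ (see \cite{GDH}, and \cite{Choi} for positive characteristic). The same growth occurs in the towers used by Miller \cite{Miller} and Morita \cite{Morita} to detect the classes $\kappa_d$.

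The Weil--Petersson form restricts to a symplectic form on any complex submanifold of moduli space. We do not settle Problem~\ref{prob} as stated, but we solve its symplectic version: the answer is exactly $d+2$. This comes from a general realization theorem.

\begin{thm}\label{thm:main}
Let $Y$ be a path-connected space and let $n\ge1$. Suppose that $a\in H^2(Y;\Q)$ and $z\in H_{2n}(Y;\Q)$ satisfy $\langle a^n,z\rangle>0$. Then there are a tower $E$ of height $n$, a symplectic form $\omega$ on $E$ and a map $f\colon E\to Y$ such that
\[
[\omega]=f^*a\qquad\text{and}\qquad f_*[E]\ \text{is a positive multiple of}\ z .
\]
\end{thm}

The inequality is clearly necessary. Thus Thom's theorem on representing rational homology by manifolds \cite{Thom} holds in the symplectic category, with positivity of the volume as the only condition.

Fine and Panov \cite{FP} proved that every closed oriented manifold $M$ of even dimension receives a map of positive degree from a symplectic manifold. Their form comes from a twistor space, and its class is not prescribed. Taking $Y=M\#\CP^n$ recovers their theorem, with a domain that is a tower and so is aspherical. Taking $Y=M$ shows that any rational class of positive top power on $M$ becomes a symplectic class under a map of positive degree. Neither statement is true with K\"ahler domains, by the results of Carlson and Toledo on hyperbolic manifolds \cite{CT}.

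Control of the class of $\omega$ is what allows us to construct submanifolds.

\begin{cor}\label{cor:sub}
Let $(X,\Omega)$ be a connected symplectic manifold, not necessarily compact, with $[\Omega]$ rational. Let $n\ge1$ and suppose that $\dim X>4n$. A class $z\in H_{2n}(X;\Q)$ has a positive multiple represented by a closed connected symplectic submanifold if and only if $\langle[\Omega]^n,z\rangle>0$. The submanifold can be taken to be a tower.
\end{cor}

\begin{proof}
Only sufficiency needs proof. We use Gromov's theorem on symplectic embeddings (\cite[3.4.2]{Gromov}, \cite[Theorem 12.1.1]{EM}). It says that an embedding $f$ of a closed symplectic manifold $(E,\omega)$ in $X$, of codimension at least four, is isotopic to one pulling $\Omega$ back to $\omega$, provided that $f^*[\Omega]=[\omega]$ and that $df$ is homotopic through injective bundle maps to a symplectic bundle map.

Take $(E,\omega,f)$ from Theorem~\ref{thm:main} and write $\dim X=2N$, so that $N\ge2n+1$. By general position we may assume that $f$ is an embedding. Its codimension is at least four. The Stiefel manifold of unitary $n$--frames in $\mathbf C^N$ is $2(N-n)$--connected, so a symplectic bundle map $TE\to f^*TX$ exists. The Stiefel manifold of real $2n$--frames in $\mathbf R^{2N}$ is $(2N-2n-1)$--connected, so this map is homotopic to $df$ through injective maps.
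\end{proof}

For $n=1$ such a statement is due to L\^e \cite{Le} and Li \cite{Li}. In higher dimensions, Donaldson's theorem \cite{Donaldson} realizes multiples of the duals of the powers of $[\Omega]$ when $X$ is closed, and L\^e \cite{Le} writes a multiple of any even-dimensional class as a \emph{difference} of two symplectic submanifolds.

Now fix $\ell\ge3$ and let $\M_g[\ell]$ be the moduli space of curves with level $\ell$ structure. It is a manifold of real dimension $6g-6$ and it carries a universal curve.

\begin{cor}\label{cor:diaz}
Let $g\ge2$ and $d\ge1$. The space $\M_g[\ell]$ contains a closed submanifold of real dimension $2d$ on which the Weil--Petersson form is symplectic if and only if $g\ge d+2$. The submanifold can be taken to be a tower.
\end{cor}

\begin{proof}
The class of the Weil--Petersson form is a positive multiple of $\kappa_1$ \cite{Wolpert}. Looijenga \cite{Looijenga} proved that tautological classes vanish on $\M_g$ in complex degree greater than $g-2$, so the condition is necessary.

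For the converse, recall that $\lambda_g\lambda_{g-1}$ vanishes on each boundary divisor of $\overline\M_g$ and pairs non-trivially with $\kappa_{g-2}$ \cite{Faber}. A class on $\overline\M_g$ that restricts to zero on $\M_g$ is a sum of Gysin images from the boundary divisors \cite[8.2.8]{Deligne}. Hence $\kappa_{g-2}\ne0$ in $H^*(\M_g;\Q)$. Faber's intersection number formula (stated in \cite{Faber}; see \cite{LX} for a proof) gives
\begin{equation}\label{eq:faber}
\kappa_1^{g-2}=\frac{2^{2g-5}\,((g-2)!)^2}{g-1}\,\kappa_{g-2}.
\end{equation}
So $\kappa_1^d\ne0$ on $\M_g$, and therefore on its finite cover $\M_g[\ell]$, whenever $d\le g-2$. Choose $z$ with $\langle\kappa_1^d,z\rangle>0$. As $6g-6>4d$, Corollary~\ref{cor:sub} applies after rescaling the form.
\end{proof}

For example, $\M_4[\ell]$ contains a closed symplectic 4--manifold, while it is unknown whether it contains a complete surface. Any improvement of Diaz's bound must therefore use more than the symplectic geometry of moduli space. By \eqref{eq:faber} and Looijenga's theorem, we also see that $d+2$ is the smallest genus $g\geq 2$ of a surface bundle with $\kappa_d\neq0$ over a tower of height $d$. We have no estimate for the genera within the tower itself.

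Like the manifolds of Atiyah, Kodaira, and Bryan and Donagi, our towers map with positive degree to a product of surfaces, and their symplectic class is pulled back from that product. In place of a branched cover, we use at each level a map that is standard on some disjoint trivial disc bundles and arbitrary elsewhere. Almost all of the area of the fiber is put in these discs, so Thurston's construction \cite{Thurston} works without enlarging the base. The discs are found with the Dold--Thom theorem \cite{DT}. The rest of the fiber is supplied by the extension of the Madsen--Weiss theorem \cite{MW} due to Galatius and Randal-Williams \cite{GRW}, which we adapt to a varying target and several boundary circles. Related homological results for several boundary components are in \cite{CM,GRW2}.

\section{The main construction}

All manifolds below are smooth and oriented. Homology has rational coefficients unless others are shown. We often use Thom's theorem that a rational homology class of positive degree in a path-connected space has a positive multiple represented by a closed connected manifold.

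Write $S^2=D_+\cup D_-$ as a union of two hemispheres, and let $x\in H^2(S^2)$ be the positive integral generator. Let $\pi\colon E\to B$ be a bundle of closed connected surfaces over a closed manifold. A \emph{marking} of $\pi$ consists of
\begin{itemize}
\item one or more disjoint, fiberwise, orientation preserving embeddings $B\times D_+\to E$, and
\item a continuous map $c\colon E\to S^2$ which is the projection on each copy of $B\times D_+$ and sends the rest of $E$ into $D_-$.
\end{itemize}
Markings pull back along smooth maps to $B$.

\begin{lem}\label{lem:form}
Let $\pi\colon E\to B$ be marked and let $\omega_B$ be a symplectic form on $B$. For every $r>0$, the class $\pi^*[\omega_B]+r\,c^*x$ contains a symplectic form that induces the given orientation of $E$.
\end{lem}

\begin{proof}
Let $\dim E=2n$. Choose a form $\varphi\,dA$ of total mass $r$, supported in the interior of $D_+$, with $\varphi\ge0$. Its pullback $\sigma$ by $c$ is a smooth closed form in the class $r\,c^*x$, and $\sigma^2=0$. This class is positive on the fiber, so by Thurston's argument \cite{Thurston} it also has a closed representative $\eta$ that restricts to a positive area form on every fiber. Put
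\[
\omega_\epsilon=\pi^*\omega_B+\epsilon\eta+(1-\epsilon)\sigma .
\]
This form lies in the required class for all $\epsilon$, and
\[
\omega_\epsilon^n=(\pi^*\omega_B+\epsilon\eta)^n+n(1-\epsilon)\,\sigma\wedge(\pi^*\omega_B+\epsilon\eta)^{n-1}.
\]
The first term is $n\epsilon\,\eta\wedge\pi^*\omega_B^{n-1}+O(\epsilon^2)$, which is positive for small $\epsilon>0$. The second vanishes outside the discs. On the discs it is $n(1-\epsilon)\varphi$ times $dA\wedge\pi^*\omega_B^{n-1}+O(\epsilon)$, so it is non-negative for small $\epsilon$.
\end{proof}

The next proposition builds one level of the tower.

\begin{prop}\label{prop:step}
Let $B$ be a closed connected manifold of dimension $m\ge0$. Let $V\to B\times S^2$ be a fibration whose fiber is path-connected with finitely generated fundamental group, and suppose that $H_{m+2}(V)\to H_{m+2}(B\times S^2)$ is non-zero. Then there are a closed connected $m$--manifold $B'$, a map $\beta\colon B'\to B$ of positive degree, and a marked bundle $\pi\colon E\to B'$ of fiber genus at least two, such that $(\beta\pi,c)\colon E\to B\times S^2$ lifts to $V$.
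\end{prop}

We postpone its proof and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a tower marked if each of its bundles is marked. The markings then define a map $\mathbf c\colon E\to(S^2)^n$. We claim:
\begin{quote}
If $M$ is a closed connected $2n$--manifold and $u\colon M\to(S^2)^n$ has positive degree, then there are a marked tower $E$ and a map $f\colon E\to M$ with $uf\simeq\mathbf c$.
\end{quote}
This is trivial for $n=0$. For $n\ge1$, put $B=(S^2)^{n-1}$ and replace $u$ by a fibration $V\to B\times S^2$. The base is simply connected, so the fiber is path-connected. Its fundamental group is an extension of $\pi_1(M)$ by a quotient of $\Z^n$, and so is finitely generated. Proposition~\ref{prop:step} gives $\beta\colon B'\to B$ and a marked bundle over $B'$ that maps to $M$. By induction there is a marked tower $E_{n-1}$ and a smooth map $E_{n-1}\to B'$ whose composition with $\beta$ is homotopic to the map given by its markings. Pulling the bundle back to $E_{n-1}$ proves the claim.

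Now represent a positive multiple of $z$ by a closed connected manifold $M_0\to Y$. For some integer $q>0$, the pullback of $qa$ to $M_0$ is induced from the hyperplane class by a map $h\colon M_0\to\CP^n$. The hypothesis says that $\deg h>0$. The quotient map
\[
\mu\colon(S^2)^n\to\SP^n(S^2)=\CP^n
\]
pulls the hyperplane class back to the sum $x_1+\dots+x_n$ of the generators. Make $h$ transverse to $\mu$. The fiber product maps to $(S^2)^n$ with degree $\deg h$, so one of its components $M$, suitably oriented, maps with positive degree.

Apply the claim to $M$, and let $f$ be the composition $E\to M\to M_0\to Y$. Then
\[
f^*a=\tfrac1q\,\mathbf c^*(x_1+\dots+x_n).
\]
Applying Lemma~\ref{lem:form} at each level shows that this class contains a symplectic form. In particular $a^n$ is positive on $E$. It is also positive on $M_0$, so $E\to M_0$ has positive degree, and $f_*[E]$ is a positive multiple of $z$.
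\end{proof}

The proof of Proposition~\ref{prop:step} uses Poincar\'e duality in its parametrized form \cite{MS}. If $X\to B$ is a fibration over a closed $m$--manifold, with fibers $X_b$, then
\begin{equation}\label{eq:duality}
H_{m+i}(X;\Z)\cong\pi_i\,\Gamma\bigl(B;\,H\Z\wedge (X_b)_+\bigr),
\end{equation}
where $\Gamma$ denotes the spectrum of sections. For $i=0$, a section $s$ of $X$ corresponds to $s_*[B]$. For $i=1$, a fiberwise map $\gamma\colon B\times S^1\to X$ corresponds to $\gamma_*[B\times S^1]$. Pulling back sections along a map $\beta\colon B'\to B$ of closed $m$--manifolds corresponds to the homomorphism $\beta^!\colon H_*(X;\Z)\to H_*(\beta^*X;\Z)$ that takes the transverse fiber product of a cycle with $B'$.

\subsection{Finding the discs}

A cycle of positive degree over $B$ usually has sheets of both signs. The discs in a marking must all be positive, so we first remove the negative sheets.

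\begin{lem}\label{lem:sections}
Let $\Phi\to B$ be a fibration with path-connected fiber over a closed connected $m$--manifold, and let $w\in H_m(\Phi;\Z)$ have positive degree over $B$. Then there are a closed connected $m$--manifold $B'$, a map $\beta\colon B'\to B$ of positive degree, and sections $s_1,\dots,s_k$ of $\beta^*\Phi$, with $k\ge1$, such that $\sum_j(s_j)_*[B']$ is a multiple of $\beta^!w$.
\end{lem}

\begin{proof}
Triangulate $B$. Passing to a minimal fibration, we may take $\Phi\to B$ to be the realization of a simplicial fiber bundle with fiber $F$. Let $\Z[F]$ be the free abelian topological group on $F$, and let $\Z[F]_k$ be its component of degree $k$. This component contains the symmetric product $\SP^kF$. By \eqref{eq:duality}, $w$ is represented by a section $\sigma$ of the associated bundle with fiber $\Z[F]_d$, where $d>0$ is the degree of $w$.

We first show that a positive multiple of $\sigma$ can be deformed into the bundle of symmetric products. This can be done over the 1--skeleton, because $\Z[F]_d$ is connected and $\pi_1(\SP^dF)\to\pi_1(\Z[F]_d)=H_1(F;\Z)$ is onto. Suppose it has been done over the $(i-1)$--skeleton, where $i\ge2$, for a multiple of degree $k$. The obstruction over an $i$--simplex is an element
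\[
o\in\pi_i(\Z[F]_k,\SP^kF,y)
\]
for some base point $y$. Multiplication by $N$ factors through the diagonal map into the $N$--fold product of this pair. It therefore sends $o$ to the sum of $N$ copies of the image of $o$ under translation by $(N-1)y$. By the Dold--Thom theorem \cite{DT}, the infinite symmetric product of $F$ is weakly equivalent to a component of $\Z[F]$, so this image is trivial for large $N$. One $N$ serves for all the $i$--simplices, and the induction continues.

We thus obtain a section $\tau$ of the fiberwise symmetric product $\SP^k_B\Phi$ that represents a multiple of $w$. As a map to the total space, $\tau$ is homotopic to a simplicial map defined on a subdivision $K$ of $B$. Let $\widetilde K\to K$ be the pullback of the quotient map
\[
\Phi\times_B\dots\times_B\Phi\longrightarrow\SP^k_B\Phi .
\]
The simplicial set $K$ is the quotient of $\widetilde K$ by the symmetric group, so $H_m(\widetilde K)\to H_m(K)$ is onto. Hence some closed connected $m$--manifold $B'\to\widetilde K$ has positive degree over $K$.

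The map from $B'$ to the fiber product consists of a map $\beta\colon B'\to B$, homotopic to $B'\to K=B$, together with $k$ sections $s_j$ of $\beta^*\Phi$. By homotopy lifting, $s_1+\dots+s_k$ is homotopic to $\beta^*\tau$ through sections. The lemma now follows from \eqref{eq:duality}.
\end{proof}

\subsection{Filling a family of circles}

The complement of the discs will come from the following statement.

\begin{lem}\label{lem:fill}
Let $X\to B$ be a fibration over a closed connected $m$--manifold, whose fiber is path-connected with finitely generated fundamental group. Let $C$ be a non-empty closed 1--manifold and let $\gamma\colon B\times C\to X$ be a map over $B$ with $\gamma_*[B\times C]=0$ in $H_{m+1}(X)$. After replacing $(C,\gamma)$ by a disjoint union of copies of itself, there exist
\begin{itemize}
\item a closed connected $m$--manifold $B'$ and a map $\beta\colon B'\to B$ of positive degree,
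\item a bundle $W\to B'$ of compact connected surfaces of genus at least two, with boundary $B'\times C$, and
\item a map $W\to X$ that covers $\beta$ and restricts to $\gamma\circ(\beta\times1)$ on the boundary.
\end{itemize}
\end{lem}

We begin with a single fiber. Let $F$ be a path-connected space and let $\gamma\colon C\to F$ be a map. Write $C_1,\dots,C_k$ for the components of $C$. We may assume that $\gamma$ is constant, with value $p_j$, on a fixed arc $J_j\subset C_j$. Let
\[
\N(\gamma)=\coprod_\Sigma\ \operatorname{Map}_\gamma(\Sigma,F)/\!\!/\operatorname{Diff}_\partial(\Sigma)
\]
be the moduli space of connected surfaces with boundary $C$, together with an extension of $\gamma$. The union is over the genus, and the double slash denotes the homotopy quotient.

Let $\MT$ be the Thom spectrum of the negative of the universal bundle over $BSO(2)$. The Pontryagin--Thom construction \cite{GMTW} assigns a point of $\Omega^{\infty-1}(\MT\wedge F_+)$ to each closed 1--manifold in $F$, and a path to each cobordism. It is natural in $F$, and it takes gluing of cobordisms to concatenation of paths. If $\T(\gamma)$ is the space of paths from the base point to the point assigned to $\gamma$, we get a map
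\[
\alpha\colon\N(\gamma)\to\T(\gamma).
\]

Let $\cS$ be the space $\N$ for one circle mapping constantly to $p_1$. It is a monoid under boundary connected sum, and it acts on $\N(\gamma)$ by boundary connected sum along a subarc of $J_1$. Under $\alpha$, each element of $\cS$ acts by a homotopy equivalence. We need the following theorem. It is the main result of \cite{GRW} for the tangential structure $BSO(2)\times F$, combined with the group completion theorem \cite{McS}.

\begin{thm}[Galatius and Randal-Williams]\label{thm:GRW}
For any path-connected space $F$, the monoid $\cS$ is homotopy commutative, and $\alpha$ induces an isomorphism
\[
H_*(\cS)[\pi_0(\cS)^{-1}]\cong H_*\bigl(\Omega^\infty(\MT\wedge F_+)\bigr).
\]
\end{thm}

Say that a map from an $\cS$--space is a \emph{stable equivalence} if it induces an isomorphism on homology once $\pi_0(\cS)$ is inverted.

If $C$ is connected, then $\alpha$ is a stable equivalence for any $\gamma$. Indeed, if $\gamma$ is non-zero in $H_1(F;\Z)$, both spaces are empty. Otherwise choose $P\in\N(\gamma)$ and let $\overline P$ be its mirror image. Boundary connected sum with $P$ and with $\overline P$ gives maps $\cS\to\N(\gamma)$ and $\N(\gamma)\to\cS$. Each composition is homotopic to the action of an element of $\cS$. So these maps are stable equivalences, and Theorem~\ref{thm:GRW} applies.

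Two difficulties arise in a family. There need not be continuously varying paths that join the components of $C$, and the elements of $\pi_0(\cS)$ need not extend to sections. We treat these in turn.

\medskip
\noindent\emph{Several circles.} We construct an $\cS$--space $\R(\gamma)$ with an equivariant map to $\N(\gamma)$, naturally in $(F,\gamma)$, such that $\R(\gamma)\to\T(\gamma)$ is a stable equivalence. If $k=1$ we take $\N(\gamma)$ itself.

For $k\ge2$, fix disjoint subarcs $J'_2,\dots,J'_k$ of $J_1$, away from the subarc where $\cS$ acts. Identify each $J_j$ and $J'_j$, for $j\geq2$, with $[0,1]$. A point of the space $\cP_q$ consists of disjoint intervals $I_0<\dots<I_q$ in $[0,1]$, together with a path $\lambda_{ij}$ in $F$ from $p_1$ to $p_j$ for each $0\le i\le q$ and $2\le j\le k$. In each $I_i$ mark three disjoint standard subintervals: left, middle and right.

A point of $\R_q$ consists of a point of $\cP_q$, a surface $\Sigma\to F$ in $\N(\gamma)$, and the following disjoint strips embedded in $\Sigma$, with ends on the boundary and with connected complement:
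\begin{itemize}
\item for all $i$ and $j$, a \emph{band} from the middle of $I_i\subset J_j'$ to the middle of $I_i\subset J_j$, mapped to $F$ along $\lambda_{ij}$;
\item for $i\ge1$ and all $j$, a \emph{bridge} from the left to the right subinterval of $I_i\subset J'_j$, mapped constantly to $p_1$.
\end{itemize}
The $i$th face map forgets everything with index $i$. For $i=0$ it also forgets the bridges with index $1$. This makes $\R_\bullet$ a semi-simplicial $\cS$--space over $\N(\gamma)$, and we let $\R(\gamma)$ be its realization.

Cutting along all the strips leaves exactly one boundary circle. The bands with $i=0$ join $C_1,\dots,C_k$ into a single circle. Each further band splits this circle in two, with the two sides of the band on different circles, and its bridge joins these again.

It follows that the fiber of $\R_q\to\cP_q$ is $\N(\gamma')$ for a single loop $\gamma'$. Gluing the strips back is a cobordism from $\gamma'$ to $\gamma$, which identifies $\T(\gamma')$ with $\T(\gamma)$. By the case of one circle and the Serre spectral sequence,
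\[
\R_q\to\cP_q\times\T(\gamma)
\]
is a stable equivalence for each $q$. The same is then true of the realizations, since localization is exact. Finally, $\cP_\bullet$ is levelwise equivalent to the semi-simplicial space $q\mapsto\Lambda^{q+1}$, where $\Lambda$ is the non-empty space of tuples of paths from $p_1$ to $p_2,\dots,p_k$. Its realization is therefore weakly contractible. So $\R(\gamma)\to\T(\gamma)$ is a stable equivalence.

\medskip
\noindent\emph{Trivial handles.} Suppose now that $\pi_1(F,p_1)$ is finitely generated. For an element $h$ of this group, let $t_h\in\pi_0(\cS)$ be a disc with one thin tube attached, where the disc maps to $p_1$ and the tube maps along $h$. Put $t=t_1$.

If $v\in\pi_0(\cS)$ is surjective on fundamental groups, then
\begin{equation}\label{eq:slide}
v\,t_h=v\,t ,
\end{equation}
since one foot of the tube can be dragged around a loop in $v$ that cancels $h$. Choose generators $h_1,\dots,h_r$ and put
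\[
e=t_{h_1}\cdots t_{h_r}\,t^{-r}\in\pi_0(\cS)[t^{-1}].
\]
By \eqref{eq:slide} we have $e^2=e$. If $e'$ comes from another generating set, then $e=ee'=e'$, so $e$ is canonical.

For any $v\in\pi_0(\cS)$, the sum of $v$ and its mirror image, with its boundary capped off, is the double of $v$. The map to $F$ extends over the handlebody $v\times[0,1]$. Hence $v\overline v$ is a product of elements $t_h$, and \eqref{eq:slide} gives $e\,v\overline v=e\,t^j$ for some $j$. Inverting $t$ and $e$ therefore inverts all of $\pi_0(\cS)$. We conclude that
\begin{equation}\label{eq:summand}
e\cdot H_*(\R(\gamma))[t^{-1}]\longrightarrow H_*(\T(\gamma))
\quad\text{is an isomorphism.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:fill}]
Apply the constructions above to each $\gamma_b\colon C\to X_b$. They are natural and preserve weak equivalences, so they give fibrations $\R\to\N\to\T$ over $B$, and a fiberwise monoid $\cS$ acting on $\R$ and $\N$.

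We first find a section of $\T$. The family $\gamma$ defines a section of the fibration with fiber $\Omega^{\infty-1}(\MT\wedge(X_b)_+)$, and a section of $\T$ is a null-homotopy of it. As $C$ is framed, its homotopy class comes from an element of
\[
\pi_1\,\Gamma\bigl(B;\Sigma^\infty(X_b)_+\bigr)
\]
through the bottom cell $S^{-2}\to\MT$. Rational stable homotopy is rational homology. So by \eqref{eq:duality} this group is rationally $H_{m+1}(X)$, and our element corresponds to $\gamma_*[B\times C]=0$. It is therefore torsion. Disjoint union corresponds to addition, so $\T$ has a section once we replace $C$ by enough copies of itself. In particular, $H_m(\T)\to H_m(B)$ is then onto.

The trivial handle $t$ is a section of $\cS$ over all of $B$. Let $\R_\infty$, $\N_\infty$ and $\T_\infty$ be the fiberwise mapping telescopes for attaching $t$. Note that $\T_\infty\simeq\T$. We claim that
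\begin{equation}\label{eq:onto}
H_*(\R_\infty)\to H_*(\T_\infty)\quad\text{is onto.}
\end{equation}

The rational chains $A_b=C_*(\cS_b)$ and $L_b=C_*(\R_b)$ form a homotopy coherent local system of algebras and modules over $B$. Since $H_*(A_b)$ is graded commutative, these can be localized at any multiplicative subset of $H_0(A_b)$, with the expected effect on homology \cite[\S7.2.3]{Lurie}. Localization is defined by a universal property. So localizing at a subset that is invariant under monodromy again gives a local system, whether or not the elements of that subset extend to sections.

The elements $t$ and $e$ are invariant, and $e$ is a central idempotent. We therefore have equivalences of local systems
\[
C_*(\R_{\infty,b})\ \simeq\ L_b[t^{-1}]\ \simeq\ L_b[t^{-1},e^{-1}]\ \oplus\ L_b[t^{-1},(1-e)^{-1}].
\]
By \eqref{eq:summand}, the first summand maps to $C_*(\T_{\infty,b})$ by an equivalence for every $b$. Taking homotopy colimits over $B$ gives the chains of the total spaces, and \eqref{eq:onto} follows.

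Consequently $H_m(\N_\infty)\to H_m(B)$ is onto. A class in the telescope comes from a finite stage, so $H_m(\N)\to H_m(B)$ is onto as well. By Thom's theorem there is a closed connected $m$--manifold $B'\to\N$ of positive degree over $B$. This map classifies a smooth bundle $W\to B'$ of connected surfaces with boundary $B'\times C$, together with the required map to $X$. Attaching $t$ twice makes the genus at least two.
\end{proof}

\subsection{Assembling the bundle}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $V_\pm$ be the parts of $V$ over $B\times D_\pm$, and let $\Phi$ be the part over $B\times\{0\}$, where $0$ is the center of $D_+$. By excision and the Thom isomorphism, $H_{m+2}(V,V_-)\cong H_m(\Phi)$. So there is an exact sequence
\[
H_{m+2}(V)\xrightarrow{\ \rho\ }H_m(\Phi)\xrightarrow{\ \partial\ }H_{m+1}(V_-).
\]
The map $\rho$ intersects a cycle with $\Phi$. It is defined integrally and commutes with the homomorphisms $\beta^!$. A section $s$ of $\Phi$ extends to a section of $V_+$ over $B\times D_+$. The restriction of this extension to $B\times\partial D_+$ represents $\partial(s_*[B])$, up to a sign that is independent of $s$.

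Choose an integral class $z\in H_{m+2}(V;\Z)$ of positive degree. Then $w=\rho(z)$ has positive degree over $B$. Apply Lemma~\ref{lem:sections} to $w$, and pull everything back to the new base, which we continue to call $B$. We now have sections $s_1,\dots,s_k$ of $\Phi$ for which $\sum_j(s_j)_*[B]$ lies in the image of $\rho$.

Extend each $s_j$ over $B\times D_+$. The boundaries of these extensions form a map $\gamma\colon B\times C\to V_-$ over $B$, where $C$ is a union of $k$ circles. By exactness, $\gamma_*[B\times C]=0$. The fiber of $V_-\to B$ is homotopy equivalent to that of $V\to B\times S^2$, so Lemma~\ref{lem:fill} applies.

After repeating each $s_j$ the same number of times, we obtain a map $B'\to B$ of positive degree and a bundle $W\to B'$ of connected surfaces that maps to $V_-$ with boundary values $\gamma$. Reverse the orientation of its fibers, and cap off each boundary component with the corresponding copy of $B'\times D_+$. The result is a bundle $E\to B'$ of closed connected surfaces of genus at least two, with a map $E\to V$ that covers $B'\to B$. The composition $E\to V\to S^2$ is the projection on each cap and sends $W$ into $D_-$, so it is a marking. This proves the proposition, and with it Theorem~\ref{thm:main}.
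\end{proof}

\end{document}
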